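\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\spn}[1]{\langle #1\rangle}

\title{Clique partitions with cliques of polynomial size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wilson proved in the 1970s that the edges of $K_n$ can be partitioned into $k$-vertex cliques whenever the divisibility conditions hold and $n\ge n_0(k)$. We show that $n_0(k)$ is polynomial in $k$. The same holds for partitions of optimal chromatic index, that is, for resolvable designs. The main new tool is a switching of polynomial size that inserts a prescribed clique into a transversal design.
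\end{abstract}

\section{Introduction}
Partitioning the edges of a graph into cliques is one of the oldest problems in combinatorics. A \emph{$K_k$-decomposition} of a graph $G$ is a partition $\cP$ of its edges into $k$-vertex cliques. It can exist only if $G$ is \emph{$K_k$-divisible}, meaning that $k-1$ divides every degree and $\binom k2$ divides $e(G)$. For $G=K_n$ such a partition is a Steiner system $S(2,k,n)$. The chromatic index $\chi'(\cP)$ is the least number of colors for the cliques of $\cP$ such that intersecting cliques get different colors. We call $\cP$ \emph{resolvable} if it splits into $K_k$-factors. For $K_n$ this says that $\chi'(\cP)$ attains the trivial lower bound $(n-1)/(k-1)$, which forces $n\equiv k \pmod{k(k-1)}$.

Wilson~\cite{Wil} proved that the divisibility conditions suffice for $K_n$ once $n\ge n_0(k)$, and Ray-Chaudhuri and Wilson~\cite{RW} did the same for resolvable designs. These theorems say little about cliques that grow with $n$. Chang's explicit versions of Wilson's theorem~\cite{Chang} give iterated exponentials for $n_0(k)$. Among the later probabilistic proofs~\cite{Kee14,GKLO,DP,Kee24}, which also cover hypergraphs, Keevash's short proof~\cite{Kee24} gives a bound of the form $\exp(k^{O(1)})$. Polynomial orders were known for approximate partitions~\cite{Kuz}, for designs that cover each pair many times~\cite{KLP}, and for the special parameters supplied by finite geometries. For general $k$, we are not aware of an earlier construction of even one Steiner system $S(2,k,n)$ with $k<n\le k^{O(1)}$.

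In this paper we prove both existence theorems with a polynomial bound.

\begin{theorem}[Designs with blocks of polynomial size]\label{thm:main}
There is an absolute constant $C$ such that the following holds for all integers $k\ge3$ and $n\ge k^C$.
\begin{enumerate}
\item[(i)] If $k-1\mid n-1$ and $k(k-1)\mid n(n-1)$, then $K_n$ has a $K_k$-decomposition.
\item[(ii)] If $n\equiv k\pmod{k(k-1)}$, then $K_n$ has a $K_k$-decomposition $\cP$ with $\chi'(\cP)=(n-1)/(k-1)$.
\end{enumerate}
\end{theorem}
\noindent
This is best possible up to the value of $C$, since by Fisher's inequality every $S(2,k,n)$ with $n>k$ has $n\ge k^2-k+1$.

\subsection{Clique partitions of dense graphs}
Our starting point is the work of Guo, Patton and Warnke~\cite{GPW} on the Prague dimension. For constant $p$, they partitioned $G_{n,p}$ into cliques of size $O(\log n)$ so that the number of cliques and the chromatic index are both optimal up to a constant factor. They identified the growth of the cliques as a principal difficulty, because most nibble results~\cite{survey} concern objects of bounded size. Packings of near-maximum cliques are studied in~\cite{AK,GM}.

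Logarithmic size is a natural limit for nibble arguments, even when the host graph is complete. Heuristically, the uncovered edges look random, and a random graph of constant density below one has no cliques of superlogarithmic size. Our next theorem passes this limit for all sufficiently dense graphs, and it gives exact decompositions.

\begin{theorem}[Clique decompositions of dense graphs]\label{thm:dense}
There is an absolute constant $C$ such that, for all $n\ge k\ge 3$, every $K_k$-divisible $n$-vertex graph with minimum degree at least $\bigl(1-(k\log n)^{-C}\bigr)n$ has a $K_k$-decomposition.
\end{theorem}
\noindent
Theorem~\ref{thm:main}(i) follows at once, since $n\ge k^{C'}$ implies $n\ge (k\log n)^C$ when $C'$ is large. For fixed $k$ and $n\to\infty$, weaker degree conditions are known to suffice~\cite{Gus,BKLO,GKLMO,Mon}. The point of Theorem~\ref{thm:dense} is that $k$ may be a power of $n$. It also gives the other usual forms of Wilson's theorem.

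\begin{corollary}[Several block sizes, and higher index]\label{cor:pbd}
There is an absolute constant $C$ such that the following holds for all $k\ge3$ and $n\ge k^C$.
\begin{enumerate}
\item[(i)] Let $k\in K\subseteq\{2,\dots,k\}$. If $\gcd\{s-1:s\in K\}$ divides $n-1$ and $\gcd\{s(s-1):s\in K\}$ divides $n(n-1)$, then the edges of $K_n$ can be partitioned into cliques with sizes in $K$.
\item[(ii)] Let $\lambda\ge1$ be an integer. If $k-1\mid\lambda(n-1)$ and $k(k-1)\mid\lambda n(n-1)$, then some multiset of $k$-subsets of $[n]$ covers every pair exactly $\lambda$ times.
\end{enumerate}
\end{corollary}

\subsection{Clique partitions of multipartite graphs}
The core of the paper is a multipartite result. We call a $k$-partite graph \emph{balanced} if each vertex has equally many neighbors in all parts other than its own. This number may depend on the vertex. Every $k$-partite graph with a $K_k$-decomposition is balanced.

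\begin{theorem}[Clique decompositions of multipartite graphs]\label{thm:partite}
There is an absolute constant $C$ such that the following holds for all $k,m\ge3$ with $m\ge(k\log m)^C$. Let $G$ be a balanced $k$-partite graph with parts of size $m$, in which each vertex has at most $m/(k\log m)^C$ non-neighbors in each other part. Then $G$ has a $K_k$-decomposition.
\end{theorem}
\noindent
A $K_k$-decomposition of the complete $k$-partite graph with parts of size $m$ is a \emph{transversal design} $\mathrm{TD}(k,m)$. It is equivalent to $k-2$ mutually orthogonal Latin squares of order $m$. Thus Theorem~\ref{thm:partite} completes sparse partial systems of polynomially many orthogonal Latin squares. For a bounded number of squares, see Barber, K\"uhn, Lo, Osthus and Taylor~\cite{BKLOT}.

\subsection{Proof strategy: repairing an almost perfect partition}
We use no nibble. Instead, transversal designs cover almost all edges, and we repair the resulting partition.

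\textbf{Step 1: Reducing to a multipartite graph.}
We split the vertices into $k$ equal parts and cover almost all edges inside the parts by iterated transversal designs. The other edges inside the parts are covered by cliques that meet one part twice and miss another. We choose these cliques so that the remaining $k$-partite graph is balanced, and then apply Theorem~\ref{thm:partite}.

\textbf{Step 2: Switching in a geometric template.}
To prove Theorem~\ref{thm:partite}, we place small transversal designs on the lines of a projective space. This template covers all of $G$ except for a sparse graph $L$. We then find a sparse graph $A$ such that $A$ and $A\cup L$ both have $K_k$-decompositions. It remains to alter the template so that it contains the cliques of $A$.

Several ingredients are borrowed. An algebraic template with local alterations is the basis of Keevash's method~\cite{Kee14}, and local alterations of Latin squares appear in Gustavsson's work~\cite{Gus}. Placing designs on lines goes back to Bose, Shrikhande and Parker~\cite{BSP}, and designs with small generated subspaces were studied by Dukes and Ling~\cite{DL}. The graph $A$ is made of the transformers from~\cite{BKLO,BKLOT}.

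The new ingredient is Lemma~\ref{lem:switch}, which inserts one clique. Rebuilding the design on the subspace spanned by $k$ points would change exponentially many cliques. We use only $O(k^2)$ planes. In them we find template cliques whose union has an automorphism that carries one of these cliques to the prescribed one.

\subsection{Organization}
Section~\ref{sec:reduce} deduces Theorems~\ref{thm:dense} and~\ref{thm:main}(ii) from Theorem~\ref{thm:partite}, which is proved in Section~\ref{sec:partite}. Section~\ref{sec:concl} lists open problems, and Appendix~\ref{app} derives Corollary~\ref{cor:pbd} from Theorem~\ref{thm:dense}.

Logarithms are natural. All implicit constants are absolute, and \emph{do not depend on the constant $C$ in the statement being proved}. We choose $C$ last and make no attempt to optimize it.

\section{Reduction to multipartite graphs}\label{sec:reduce}
In this section we assume Theorem~\ref{thm:partite}. When the vertices of a graph are split into parts, an edge is \emph{inner} if it lies inside a part, and is a \emph{cross} edge otherwise.

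\subsection{Auxiliary results}
Chowla, Erd\H os and Straus~\cite{CES} proved that for all large $m$ there are at least $m^{1/91}/3$ mutually orthogonal Latin squares of order $m$. Since $k-1$ such squares give a resolvable $\mathrm{TD}(k,m)$, we may state their theorem as follows.

\begin{lemma}\label{lem:CES}
There is an integer $c_0\ge2$ such that a resolvable $\mathrm{TD}(k,m)$ exists whenever $k\ge3$ and $m\ge k^{c_0}$.
\end{lemma}

\begin{lemma}\label{lem:iterate}
Let $g\ge k^{c_0}$ and $j\ge0$. The complete graph on $k^jg$ vertices, with the edges of $k^j$ vertex-disjoint copies of $K_g$ removed, has a resolvable $K_k$-decomposition.
\end{lemma}
\begin{proof}
The case $j=0$ is trivial. Otherwise split the vertices into $k$ equal parts. Apply Lemma~\ref{lem:CES} to the cross edges and induction inside each part, uniting corresponding factors from the $k$ parts.
\end{proof}

A hypergraph is \emph{linear} if any two of its edges share at most one point.

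\begin{lemma}\label{lem:random}
Let $\cH$ be a linear hypergraph on $N$ points with edges of size at most $s$. Let $B$ be an $N$-vertex graph of maximum degree at most $d$, where $d\ge N^{2/3}$. Identify the two vertex sets by a uniformly random bijection. With probability at least $1-N\exp(-N^{1/3}/8)$, every point lies in at most $3sd$ edges of $\cH$ that contain an edge of $B$.
\end{lemma}
\begin{proof}
Fix a point $z$. At most $d$ edges of $\cH$ contain an edge of $B$ incident to $z$. Let $Y$ count the edges $\ell\ni z$ of $\cH$ for which $\ell\setminus\{z\}$ contains an edge of $B$. The sets $\ell\setminus\{z\}$ are disjoint. Hence $\mathbb EY\le (sN/2)\cdot d/(N-1)\le sd$, and a transposition changes $Y$ by at most $2$. Azuma's inequality for random permutations~\cite{McD} gives $\mathbb P(Y\ge sd+d)\le\exp(-d^2/(8N))$. Now take a union bound over $z$.
\end{proof}

Suppose that there are $s\in\{k,k+1\}$ parts. For distinct $i,j\in[k]$, an $s$-vertex clique has \emph{type} $(i,j)$ if it has two vertices in part $i$, none in part $j$, and one in every other part. Such a clique has exactly one inner edge.

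\begin{lemma}[Symmetric covers]\label{lem:cover}
Let $t\ge1$, and suppose that each part $i\in[k]$ contains a $2(k-1)t$-regular graph $I_i$ on $\nu$ vertices. After adding new vertices, called \emph{fillers}, we can extend the edges of $I_1,\dots,I_k$ to edge-disjoint $s$-vertex cliques such that:
\begin{enumerate}
\item[(a)] each vertex of $I_i$ lies in exactly $2t$ cliques of type $(i,j)$ for each $j\in[k]\setminus\{i\}$, and in no others;
\item[(b)] each filler lies in exactly two cliques, which have opposite types $(i,j)$ and $(j,i)$.
\end{enumerate}
In the union of these cliques, each filler therefore has two neighbors in every other part. Each vertex of $I_i$ has $2(k-2)t$ neighbors in every part $j\in[k]\setminus\{i\}$, and $2(k-1)t$ neighbors in part $k+1$ if $s=k+1$.
\end{lemma}
\begin{proof}
By Petersen's theorem, a regular graph of even degree splits into $2$-factors. So we can label the edges of $I_i$ by $[k]\setminus\{i\}$ such that each label class is $2t$-regular. Each class has $h=\nu t\ge s$ edges. Given $i<j$, let $(e_x)_{x\in\mathbb Z_h}$ be the edges of $I_i$ labeled $j$, and let $(f_x)_{x\in\mathbb Z_h}$ be the edges of $I_j$ labeled $i$. For $x\in\mathbb Z_h$ and $l\in[s]\setminus\{i,j\}$, add a new vertex $z_{x,l}$ to part $l$. Take the cliques
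\[
e_x\cup\{z_{x,l}:l\ne i,j\}\qquad\text{and}\qquad f_x\cup\{z_{x+l,l}:l\ne i,j\}.
\]
Since $h\ge s$, any two of the resulting cliques share at most one vertex.
\end{proof}

Let $w$ be the power of two with $k\le w<2k$, and let $J$ be the complete $k$-partite graph with parts of size $w$. The graphs of the affine maps $\mathbb F_w\to\mathbb F_w$, restricted to $k$ arguments, form a $K_k$-decomposition of $J$. The degree of $J$ is a multiple of $2(k-1)$, so Lemma~\ref{lem:cover} applies to copies of $J$.

We shall build configurations on new vertices and then map them into the host graph. The map must be injective on edges, but not on vertices.

\begin{lemma}[Greedy embedding]\label{lem:embed}
Let $D\ge1$, $\alpha m\ge1$ and $\sqrt\alpha\le 1/(100k^6D^2)$. Let $G$ be a graph with parts of size $m$, in which each vertex has at most $\alpha m$ non-neighbors in each other part. Let $\Gamma$ be a graph on $V(G)\cup W$, where $W$ is a set of new vertices, each assigned to a part. Assume that:
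\begin{enumerate}
\item[(a)] $|W|\le\alpha m^2$, and the degrees of $\Gamma$ are at most $\alpha m$ on $V(G)$ and at most $D$ on $W$;
\item[(b)] every cross edge of $\Gamma$ meets $W$, and the inner edges meeting $W$ form vertex-disjoint copies of $J$ inside $W$;
\item[(c)] if there is such a copy, then each part of $G$ contains at least $m^2/(8k^4)$ edge-disjoint copies of $J$, called \emph{tiles}.
\end{enumerate}
Then the identity on $V(G)$ extends to a part-preserving map that sends these copies of $J$ isomorphically onto distinct tiles, and the cross edges of $\Gamma$ to distinct edges of $G$. The images of the cross edges form a graph of maximum degree at most $3D\sqrt\alpha\, m$.
\end{lemma}
\begin{proof}
Split $W$ into pieces, namely the copies of $J$ and the remaining single vertices. We place the pieces one at a time, regarding $V(G)$ as already placed. When placing a piece $P$, we forbid the following vertices of its part:
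\begin{itemize}
\item those that are already the image of at least $\sqrt\alpha\, m$ vertices of $W$;
\item the images of placed vertices that share a neighbor in $W$ with a vertex of $P$;
\item for each placed neighbor $u$ of $P$, those not joined to the image of $u$ by an unused edge of $G$.
\end{itemize}
By the first rule, the used cross edges always have maximum degree at most $\alpha m+D(\sqrt\alpha\, m+1)\le3D\sqrt\alpha\, m$. Since $|P|\le2k^2$, at most $11k^2D^2\sqrt\alpha\, m<m$ vertices are forbidden. Each vertex lies in at most $m$ tiles. So at most $12k^2D^2\sqrt\alpha\, m^2<m^2/(8k^4)$ tiles are already used or contain a forbidden vertex. Hence $P$ can be placed.

By the second rule, distinct neighbors of a vertex of $W$ have distinct images. Thus the cross edges created in one step are distinct, and by the third rule they are unused edges of $G$.
\end{proof}

\subsection{Dense graphs: proof of Theorem~\ref{thm:dense}}
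Let $G$ be as in the theorem, and set $\Lambda:=k\log n\ge3$ and $\theta:=\Lambda^{-C/4}$. Since the minimum degree is at most $n-1$, we have $n\ge\Lambda^C$, and so $\theta\ge n^{-1/4}$. By choosing $C$ large, we make $n$ large and $\theta$ smaller than any fixed power of $1/\Lambda$.

\subsubsection{Covering most inner edges}
Let $a$ be minimal with $k^a\ge1/\theta$, and write $n=wk^{a+1}g+r$ with $0\le r<wk^{a+1}$. Then $r\le2k^3/\theta\le\theta n/k$ and $g\ge k^{c_0}$.

We first remove $r$ vertices, one at a time. The Hajnal--Szemer\'edi theorem~\cite{HS} says that an $N$-vertex graph with $t\mid N$ and minimum degree at least $(1-1/t)N$ has a $K_t$-factor. We apply it with $t=k-1$ to the current neighborhood of the vertex being removed. This covers all edges at that vertex by copies of $K_k$, whose edges we delete. Throughout, the graph stays $K_k$-divisible and each vertex has at most $\theta n+rk\le2\theta n$ non-neighbors, so the theorem applies each time. We call the remaining graph $G$ again.

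Split $V(G)$ into parts $V_1,\dots,V_k$ of size $m:=wk^ag\ge n/(2k)$, and split each part into $k^ag$ cells of size $w$. Call two cells of a part a \emph{bad pair} if $G$ misses an edge between them. Each cell is in at most $2w\theta n$ bad pairs. By Lemma~\ref{lem:random}, we can place the cliques of Lemma~\ref{lem:iterate} on the cells of $V_i$ so that each cell lies in at most $\Lambda^{O(1)}\theta m$ cliques containing a bad pair. Each of the other cliques gives a copy of $J$ in $G[V_i]$, which we call a tile. The tiles are edge-disjoint, and each part has at least $(m/w)^2/(2k^2)\ge m^2/(8k^4)$ of them.

Let $I$ be the graph of inner edges that lie in no tile. Since $wg\le\theta m$, there is $\alpha$ with $\theta\le\alpha\le\Lambda^{O(1)}\theta$ such that $\Delta(I)\le\alpha m$ and every vertex of $G$ has at most $\alpha m$ non-neighbors.

\subsubsection{Balancing the pairs of parts}
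Put $E:=\alpha m^2$. Form a graph $G_1$ from the cross edges of $G$ and the edges of $I$ by adding vertex-disjoint copies of $J$ on new vertices. We add the same number of copies to each part, so that each part gains $\ell$ edges with $4k^2E\le\ell\le5k^2E$. Since $J$ has a $K_k$-decomposition, $G_1$ is $K_k$-divisible.

Let $\ell_i=\ell\pm E$ be the number of edges of $G_1$ in part $i$, and let $e_{ij}=m^2\pm E$ be the number between parts $i$ and $j$. By divisibility, the numbers
\[
t_i:=\frac{2\ell_i+\sum_{j\ne i}e_{ij}}{k-1},\qquad
c:=\frac{e(G_1)}{\binom k2}=\frac1k\sum_i t_i,\qquad
\mu_{ij}:=t_i+t_j-c-e_{ij}
\]
are integers. Direct calculation gives
\begin{equation}\label{eq:mu}
\mu_{ij}=\frac{2\ell}{k-1}\pm7E,\qquad \sum_{j\ne i}\mu_{ij}=2\ell_i+c-t_i,\qquad \sum_{i<j}\mu_{ij}=\sum_i\ell_i .
\end{equation}

We claim that there are integers $n_{ij}\ge0$, for $i\ne j$, with
\begin{equation}\label{eq:nij}
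n_{ij}+n_{ji}=\mu_{ij}\qquad\text{and}\qquad\sum_{j\ne i}n_{ij}=\ell_i .
\end{equation}
Start by splitting each $\mu_{ij}$ as evenly as possible, so that $n_{ij}=\ell/(k-1)\pm4E$. The errors $\varepsilon_i:=\ell_i-\sum_jn_{ij}$ sum to zero and satisfy $|\varepsilon_i|\le4kE$. For each $i<k$, add $\varepsilon_i$ to $n_{ik}$ and subtract it from $n_{ki}$. This gives~\eqref{eq:nij}, and all entries are nonnegative because $\ell\ge4k^2E$.

Extend each inner edge of $G_1$ to a $k$-vertex clique by adding $k-2$ new vertices of its own, in such a way that exactly $n_{ij}$ cliques have type $(i,j)$. Let $\cK$ be this family of cliques. By~\eqref{eq:mu} and~\eqref{eq:nij} we have $\sum_j(n_{ij}-n_{ji})=t_i-c$. Hence the number of edges of $\bigcup\cK$ between parts $i$ and $j$ is
\begin{equation}\label{eq:pairs}
|\cK|+(t_i-c)+(t_j-c)-n_{ij}-n_{ji}=e_{ij}+|\cK|-c .
\end{equation}

\subsubsection{Balancing the vertices}
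Let $v$ be an old or new vertex of part $l$, and let $h\ne l$. Define $f_h(v)$ to be the number of neighbors of $v$ in part $h$ in $G$, minus the corresponding number in $\bigcup\cK$. The first number is zero if $v$ is new. The graphs $G_1$ and $\bigcup\cK$ have the same inner edges, and all their degrees are divisible by $k-1$. Therefore
\[
b_h(v):=f_h(v)-\frac1{k-1}\sum_{h'\ne l}f_{h'}(v)
\]
is an integer, and $\sum_hb_h(v)=0$. By~\eqref{eq:pairs}, the sum of $f_h(v)$ over part $l$ does not depend on $h$. So the sum of $b_h(v)$ over part $l$ is zero. Moreover $|b_h(v)|\le2\alpha m$ for old vertices, and $|b_h(v)|\le2k^2$ for new ones.

We now enlarge $\cK$ until every $b_h(v)$ vanishes. Let $v\ne v'$ lie in part $l$, and let $i,j\ne l$ be distinct. Add one new copy of $J$ to each part, and cover these copies as in Lemma~\ref{lem:cover}, with $s=k$. Pick a filler $z$ in part $l$ whose two cliques have types $(i,j)$ and $(j,i)$. Replace $z$ by $v$ in the first clique and by $v'$ in the second, and add all cliques of the cover to $\cK$. This \emph{transfer} changes $(b_i(v),b_j(v))$ by $(-1,1)$ and $(b_i(v'),b_j(v'))$ by $(1,-1)$. No other value changes, and the added vertices have all values $b_h$ equal to zero. The cliques stay edge-disjoint, since each added clique contains at most one earlier vertex.

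In each part $l$, fix some $j\ne l$. For each $i\ne j,l$, make transfers from vertices with $b_i>0$ to vertices with $b_i<0$ until $b_i$ vanishes on the part. Then $b_j$ vanishes as well. A vertex $v$ takes part in at most $\sum_h|b_h(v)|$ transfers, computed with the initial values. Each transfer adds $k^{O(1)}$ vertices of degree $k^{O(1)}$.

Thus $\Gamma:=\bigcup\cK$ satisfies the assumptions of Lemma~\ref{lem:embed}, with $D=k^{O(1)}$ and with $\Lambda^{O(1)}\theta$ in place of $\alpha$. The images of the cliques of $\cK$ are edge-disjoint copies of $K_k$ in $G$. Their inner edges are exactly those of $I$ and of some of the tiles. We delete these copies, and decompose each unused tile into copies of $K_k$.

What is left is a $k$-partite graph. In it, the degree of a vertex to part $h$ is the sum of $f_h$ over its preimages, so the graph is balanced. Each vertex has at most $\Lambda^{O(1)}\sqrt\theta\, m$ non-neighbors in each other part. Since $k\log m\le\Lambda$ and $m\ge\Lambda^{C-2}$, Theorem~\ref{thm:partite} applies when $C$ is large. This completes the proof.\qed

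\subsection{Resolvable designs: proof of Theorem~\ref{thm:main}(ii)}
We construct three resolvable designs of polynomial order, and then combine them using Corollary~\ref{cor:pbd}(i).

\subsubsection{Three special orders}
Let $j$ be a large even absolute constant. For $t\in\{k^{c_0},k^{c_0}+1,k^{c_0}+2\}$, put $g:=2(k-1)t+1$ and $m:=k^{j-1}g$. We show that $K_{km}$ has a resolvable $K_k$-decomposition.

Split its vertices into parts $V_1,\dots,V_k$ of size $m$. By Lemma~\ref{lem:iterate}, we can remove $K_k$-factors made of inner edges until each part contains only vertex-disjoint copies of $K_g$. These form a $2(k-1)t$-regular graph $I_i$ on $V_i$. We also remove $2t$ factors of a resolvable $\mathrm{TD}(k,m)$ from the cross edges. Now add a part $V_{k+1}$ of $m$ \emph{colors}, joined to all other vertices.

Cover the graphs $I_i$ as in Lemma~\ref{lem:cover}, with $s=k+1$. Embed the fillers by Lemma~\ref{lem:embed}, with $\alpha=k^3g/m=k^{4-j}$ and $D=2k$, and delete the resulting copies of $K_{k+1}$. Apart from the contribution of the fillers mapped to it, a vertex of $V_i$ has now lost $2t+2(k-2)t=2(k-1)t$ edges to every other original part. It has lost the same number to $V_{k+1}$. Each filler contributes equally to all other parts. So the remaining $(k+1)$-partite graph is balanced.

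In this graph each vertex has at most $k^{5-j/2}m$ non-neighbors in each other part. Since $(k+1)\log m\le(j+c_0+2)k^2$, a large constant $j$ makes Theorem~\ref{thm:partite} applicable for all $k\ge3$. Together with the deleted cliques, we obtain a decomposition into copies of $K_{k+1}$, each containing exactly one color. The copies containing a given color form a $K_k$-factor of $K_{km}$ once that color is removed. These factors complete the required decomposition.

\subsubsection{All orders}
The three designs have order $(k-1)r_t+1$, where
\[
r_t=1+ku_t,\qquad u_t=1+k+\dots+k^{j-2}+2k^{j-1}t .
\]
Both $r_t$ and $u_t$ are coprime to $k$, and $u_t$ is odd because $j$ is even. Taking first and second differences in $t$ shows that $\gcd_t(r_t-1)$ divides $2k^j$ and that $\gcd_t r_t(r_t-1)$ divides $8k^{2j}$. Hence the first gcd divides $k$. If $k$ is even, so does the second. If $k$ is odd, then some $r_t$ is $2$ modulo $4$, so the second gcd divides $2k$.

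Now let $n\equiv k\pmod{k(k-1)}$ with $n\ge k^C$, and put $r:=(n-1)/(k-1)$. Then $k\mid r-1$ and $\operatorname{lcm}(2,k)\mid r(r-1)$. Since $r_t=k^{O(1)}$, for large $C$ Corollary~\ref{cor:pbd}(i) partitions the pairs of $[r]$ into blocks whose sizes are among the $r_t$.

We finish with the construction of Ray-Chaudhuri and Wilson~\cite{RW}. Take the vertex set $([r]\times[k-1])\cup\{\infty\}$, and let $C_x:=(\{x\}\times[k-1])\cup\{\infty\}$. For each block $B$, place one of the three designs on $\bigcup_{x\in B}C_x$ so that its cliques through $\infty$ are the sets $C_x$. For each $x\in[r]$, unite the factors containing $C_x$ over all blocks $B\ni x$, taking $C_x$ only once. This gives $r$ factors that partition the edges of $K_n$.\qed

\section{Switching in a geometric template: proof of Theorem~\ref{thm:partite}}\label{sec:partite}
Let $G$ be as in Theorem~\ref{thm:partite}. In this section we set $\Lambda:=k\log m$ and $\theta:=\Lambda^{-C/4}\ge m^{-1/4}$. Each vertex has at most $\theta m$ non-neighbors in each other part. From Section~\ref{sec:reduce} we use only Lemmas~\ref{lem:CES} and~\ref{lem:random}.

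\subsection{The template}
We first note that $G$ has a $K_k$-factor. Indeed, given a $K_i$-factor on the first $i$ parts, join each of its cliques to its common neighbors in part $i+1$. This bipartite graph has minimum degree at least $(1-k\theta)m\ge m/2$, so it has a perfect matching.

We may therefore write $V(G)=X\times[k]$, where the parts are the sets $X\times\{i\}$ and each \emph{diagonal} $\{x\}\times[k]$ is a clique of $G$. Call a pair $xy$ from $X$ \emph{bad} if $(x,i)(y,j)\notin E(G)$ for some $i\ne j$. Each $x$ lies in at most $k^2\theta m$ bad pairs.

Let $q_0:=\Lambda^{c_0+2}$, $a:=\lfloor\log m/\log q_0\rfloor$ and $\rho:=m^{1/a}$. For large $C$ we have $a\ge3$ and $q_0\le\rho\le q_0^2$. For every large $\rho$ there is a prime $q\in[\rho,\rho+\rho^{2/3}]$, see~\cite{BHP}. This prime satisfies
\[
q\le\Lambda^{O(1)}\qquad\text{and}\qquad m\le q^a\le m\exp(a\rho^{-1/3})\le2m .
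\]
So the projective space $\mathrm{PG}(a,q)$ has between $m$ and $4m$ points. From now on, points, lines and planes belong to this space, and $\spn{\cdot}$ denotes the span. For a set $\cU$ of lines, let $\Delta(\cU)$ be the largest number of its lines through one point of the space.

Embed $X$ in the space by a uniformly random injection. By the Chernoff bound for hypergeometric variables~\cite[Theorem~2.10]{JLR}, a given line has fewer than $q/8$ points of $X$ with probability at most $e^{-q/32}=o(m^{-2})$. We combine this with Lemma~\ref{lem:random}, applied to the lines and to the graph of bad pairs padded with isolated vertices. We obtain an embedding in which every line has at least $q/8\ge k^{c_0}$ points of $X$, and the set $\cU_0$ of lines containing a bad pair satisfies
\begin{equation}\label{eq:U0}
\Delta(\cU_0)\le\Lambda^{O(1)}\theta m .
\end{equation}

For each line $\ell$, take a resolvable transversal design on $(\ell\cap X)\times[k]$, labeled so that one of its factors consists of diagonals. Let $\cT_\ell$ be the set of its other cliques. The $k$ vertices of such a clique lie over $k$ distinct points of $\ell$. The family $\cT_\ell$ covers each pair $(x,i)(y,j)$ with $i\ne j$ and distinct $x,y\in\ell\cap X$ exactly once. Hence the diagonals and the families $\cT_\ell$ together form a $\mathrm{TD}(k,m)$, which we call the \emph{template} $\cT$.

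If $\ell\notin\cU_0$, then all members of $\cT_\ell$ are cliques of $G$. Let $\cT^*$ consist of these cliques and the diagonals, and let $L$ be the graph of edges of $G$ not covered by $\cT^*$. Then $L$ is balanced, and the ends of each of its edges lie over distinct points. By~\eqref{eq:U0},
\begin{equation}\label{eq:L}
\Delta(L)\le kq\,\Delta(\cU_0)\le\Lambda^{O(1)}\theta m .
\end{equation}

\subsection{Inserting one clique}
The following lemma is the source of our polynomial bounds.

\begin{lemma}[Switching lemma]\label{lem:switch}
Let $Q=\{(y_i,i):i\in[k]\}$ with all $y_i\in X$, and let $B=\{(x_i,i):i\in[k]\}\in\cT$. Suppose that for all $i\ne j$, both
\begin{equation}\label{eq:planes}
\spn{x_i,y_i,y_j}\qquad\text{and}\qquad\spn{x_i,y_i,x_j}
\end{equation}
are planes. Then there is a family $\cB\subseteq\cT$ whose union has a $K_k$-decomposition containing $Q$. Moreover, each member of $\cB$ belongs to $\cT_\ell$ for some line $\ell$ in one of the planes~\eqref{eq:planes}.
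\end{lemma}
\begin{proof}
Fix $i\in[k]$. Let $S_i$ be the set of points of $X$ that lie in one of the planes~\eqref{eq:planes} for this $i$ and some $j\ne i$, but not on the line $\spn{x_i,y_i}$. By assumption, $x_j,y_j\in S_i$ for all $j\ne i$. Put
\[
N_i:=S_i\times([k]\setminus\{i\}).
\]
For $u\in\{x_i,y_i\}$, let $\cB(u,i)$ be the set of template cliques that contain $(u,i)$ and a vertex of $N_i$.

Each clique in $\cB(u,i)$ belongs to $\cT_\ell$ for a line $\ell=\spn{u,z}$ with $z\in S_i$. This line lies in one of the planes defining $S_i$, and it meets $\spn{x_i,y_i}$ only in $u$. So all other vertices of the clique lie in $N_i$. Thus the neighborhood of $(u,i)$ in $\bigcup\cB(u,i)$ is exactly $N_i$.

Let $\cB$ be the union of all $2k$ families $\cB(u,i)$, and let $\Gamma$ be the graph that $\cB$ decomposes. Suppose that a clique of $\cB(u',j)$ contains $(u,i)$, where $(u',j)\ne(u,i)$. Then $j\ne i$, and so $(u',j)\in N_i$. Hence this clique already belongs to $\cB(u,i)$. It follows that
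\[
N_\Gamma\bigl((x_i,i)\bigr)=N_i=N_\Gamma\bigl((y_i,i)\bigr)\qquad\text{for every }i\in[k].
\]
So exchanging $(x_i,i)$ and $(y_i,i)$ is an automorphism of $\Gamma$. The product $\sigma$ of these $k$ disjoint transpositions is an automorphism as well, and therefore $\sigma(\cB)$ is a $K_k$-decomposition of $\Gamma$. Finally $B\in\cB(x_1,1)$, since $(x_2,2)\in N_1$. Thus $\sigma(\cB)$ contains $\sigma(B)=Q$.
\end{proof}

\subsection{Absorbing the leftover}
We first build an absorber for $L$ on new vertices. We then map it into $G$, and finally insert its cliques into $\cT^*$.

\subsubsection{Construction of the absorber}
\begin{lemma}\label{lem:absorber}
There is a $k$-partite graph $A$ on $V(G)\cup W$, where $W$ is a set of at most $2k^3e(L)$ new vertices, such that:
\begin{enumerate}
\item[(a)] $V(G)$ is independent in $A$, and both $A$ and $A\cup L$ have $K_k$-decompositions;
\item[(b)] each $v\in V(G)$ has degree $(k-2)\deg_L(v)$ in $A$, and each vertex of $W$ has degree at most $4k^2$;
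\item[(c)] if a vertex of $W$ has neighbors in $V(G)$, then these are the two ends of an edge of $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a $k$-partite graph a \emph{lift} if each vertex has exactly one neighbor in each other part. Let $F$ be a lift, and let $\varphi:F\to F'$ be a part-preserving homomorphism that is bijective on edges, where $F$ and $F'$ are vertex-disjoint. Following~\cite{BKLO,BKLOT}, we construct a \emph{transformer} $T$ for which both $T\cup F$ and $T\cup F'$ have $K_k$-decompositions.

For each edge $e$ of $F$, take a set $Z_e$ of $k-2$ new vertices $z_{e,l}$, one in each part $l$ missed by $e$. Let $x$ be a vertex of $F$ in part $i$, and let $e_j$ be its edge to part $j$. Fix a cyclic permutation $\pi$ of $[k]\setminus\{i\}$. The sets
\[
R_{x,s}:=\{z_{e_j,\pi^s(j)}:j\ne i\}\qquad(1\le s\le k-2)
\]
partition $\bigcup_{e\ni x}Z_e$, and each has one vertex in every part other than $i$. Any two of the sets $Z_e$ and $R_{x,s}$ share at most one vertex. To form $T$, make all these sets cliques, and join each $Z_e$ to the ends of $e$ and of $\varphi(e)$. Then the cliques $Z_e\cup e$ and $R_{x,s}\cup\{\varphi(x)\}$ decompose $T\cup F$. Likewise, the cliques $Z_e\cup\varphi(e)$ and $R_{x,s}\cup\{x\}$ decompose $T\cup F'$.

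Since $L$ is balanced, we can split each of its vertices into copies that have one edge to each other part. This gives a lift $F_1$ that maps onto $F_0:=L$ bijectively on edges. The parts of a lift have a common size $\nu$. After identifying each with $[\nu]$, the lift is described by permutations $\pi_{ij}$ for $i<j$, with $(u,i)$ adjacent to $(\pi_{ij}(u),j)$.

Let $\tau$ be a permutation with $\tau^2=\mathrm{id}$, and replace a single $\pi_{ij}$ by $\pi_{ij}\tau$. The old and new lifts map bijectively on edges onto the same graph, obtained by identifying $(u,i)$ with $(\tau(u),i)$ for all $u$. That graph is simple and has maximum degree at most $2(k-1)$. Every permutation is a product of two such $\tau$, as each cycle is a product of two reflections. So at most $2\binom k2$ replacements make every $\pi_{ij}$ the identity, and the lift is then a disjoint union of cliques.

We thus obtain vertex-disjoint graphs $F_0,F_1,\dots,F_h$ with $h\le2k^2$, where $F_h$ is a disjoint union of copies of $K_k$, and $F_{i-1}$ and $F_i$ are linked by a transformer $T_i$. Put $A:=\bigcup_{i=1}^h(T_i\cup F_i)$. Then $A$ has a $K_k$-decomposition, and so does
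\[
A\cup L=F_h\cup\bigcup_{i=1}^h(F_{i-1}\cup T_i).
\]
Each $T_i\cup F_i$ adds at most $(k-1)e(L)$ vertices. A vertex $z_{e,l}$ has degree at most $3k$. A vertex of $F_i$ with $i\ge1$ has degree at most $2(k-1)(2k-3)\le4k^2$. The remaining claims hold because only $T_1$ touches $V(G)$.
\end{proof}

\subsubsection{Placing the absorber on distinct lines}
\begin{lemma}\label{lem:place}
The projection $V(G)\to X$ extends to a map $\psi:V(A)\to X$ with the following properties. For each edge $uv$ of $A$, the span $\spn{\psi(u),\psi(v)}$ is a line outside $\cU_0$, and distinct edges give distinct lines. Adding these lines to $\cU_0$ gives a set $\cU_1$ with $\Delta(\cU_1)\le\eta m$, where $\theta\le\eta\le\Lambda^{O(1)}\sqrt\theta$.
\end{lemma}
\begin{proof}
By~\eqref{eq:U0}, \eqref{eq:L} and Lemma~\ref{lem:absorber}, there is $\alpha$ with $\theta\le\alpha\le\Lambda^{O(1)}\theta$ such that $\Delta(\cU_0)\le\alpha m$, $|W|\le\alpha m^2$, and $\deg_A(v)\le\alpha m$ for all $v\in V(G)$. Put $D:=4k^2$ and $\eta:=2D(q+1)\sqrt\alpha$.

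We place the vertices of $W$ one at a time. Let $\cU$ consist of $\cU_0$ and the lines created so far. Call a point \emph{full} if it is the image of at least $\sqrt\alpha\, m$ vertices of $W$, or if it lies on at least $\sqrt\alpha\, m$ lines of $\cU\setminus\cU_0$. Since $e(A)\le D|W|$, there are never more than $\eta m$ full points.

Let $v\in W$ be the next vertex, and let $u_1,\dots,u_d$ be its placed neighbors, including those in $V(G)$. We choose $\psi(v)\in X$ such that:
\begin{enumerate}
\item[(1)] it is not full, and it differs from the image of each placed vertex that is adjacent to $v$ or shares with $v$ a neighbor in $W$;
\item[(2)] it lies on no line through two of the points $\psi(u_i)$;
\item[(3)] no line $\spn{\psi(u_i),\psi(v)}$ belongs to $\cU$ or contains a full point other than $\psi(u_i)$.
\end{enumerate}
The points $\psi(u_i)$ are distinct, by Lemma~\ref{lem:absorber}(c) and by rule~(1) in earlier steps. So the rules create $d$ distinct new lines.

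Up to and including the step in which it becomes full, a point gains at most $\sqrt\alpha\, m+D$ lines. Afterwards it gains lines only from edges of $A$ at its preimages, of which there are at most $k\alpha m+D(\sqrt\alpha\, m+1)$. Hence $\Delta(\cU)\le4D\sqrt\alpha\, m\le\eta m$ throughout. The three rules therefore exclude at most
\[
(\eta m+D+D^2)+D^2(q+1)+2D(q+1)\eta m\le\Lambda^{O(1)}\sqrt\theta\, m<m
\]
points, so a choice is always available.
\end{proof}

Send each vertex $v$ in part $i$ of $A$ to $(\psi(v),i)$. This maps the edges of $A$ injectively into $G-L$, and we write $A'$ for the image. Both $A'$ and $A'\cup L$ have $K_k$-decompositions. Let $\cQ$ be one for $A'$. Each $Q=\{(y_i,i):i\in[k]\}\in\cQ$ has $\binom k2$ \emph{private lines} $\spn{y_i,y_j}$. They belong to $\cU_1\setminus\cU_0$, and no line is private to two cliques. In particular $|\cQ|\le|\cU_1|\le4\eta m^2$.

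\subsubsection{Choosing disjoint switchings}
We process the cliques $Q\in\cQ$ in turn. We maintain a set $\cU$ of lines, initially equal to $\cU_1$. Now call a point \emph{full} if it lies on at least $\sqrt\eta\, m$ lines of $\cU\setminus\cU_1$. For each $Q$ we choose $B\in\cT$ such that all spans in~\eqref{eq:planes} are planes, and
\begin{enumerate}
\item[(4)] these planes contain no line of $\cU$ except for private lines of $Q$;
\item[(5)] they contain no full point except for points on private lines of $Q$.
\end{enumerate}
We then add all lines of these planes to $\cU$.

One step adds at most $s:=2k^2(q^2+q+1)(q+1)$ point--line incidences. Put $\gamma:=4s\sqrt\eta\le\Lambda^{O(1)}\theta^{1/4}$. There are never more than $s|\cQ|/(\sqrt\eta\, m)\le\gamma m$ full points. By~(5), a full point gains lines only in steps where it lies on a private line of $Q$, and there are at most $\eta m$ such steps. Thus at all times
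\[
\Delta(\cU)\le\eta m+(\sqrt\eta\, m+s)+s\eta m\le\gamma m .
\]

It remains to show that a suitable $B$ always exists. Call $x\in X$ \emph{good for a point} $y$ if $x\ne y$, the line $\spn{x,y}$ is not in $\cU$, and it has no full point other than $y$. At most $1+2q\gamma m$ points are not good for $y$.

Call $x\in X$ \emph{good for a line} $\ell$ if $x\notin\ell$, and the plane $\spn{\ell,x}$ contains no line of $\cU\setminus\{\ell\}$ and no full point outside $\ell$. Any two lines of a projective plane meet, and at most $(q+1)\gamma m$ lines of $\cU\setminus\{\ell\}$ meet $\ell$. Each of them lies in only one plane through $\ell$, as does each full point outside $\ell$. So at most
\[
q+1+(q^2+q+1)(q+2)\gamma m=O(q^3\gamma m)
\]
points are not good for $\ell$.

Choose $B=\{(x_i,i):i\in[k]\}$ uniformly from $\cT$. Since $\cT$ is a transversal design, $(x_i,x_j)$ is uniform on $X\times X$ whenever $i\ne j$. Hence with probability $1-O(k^2q^3\gamma)>0$ the following holds for all $i\ne j$: the point $x_i$ is good for $y_i$ and for $\spn{y_i,y_j}$, and $x_j$ is good for $\spn{x_i,y_i}$. For such a $B$, all spans in~\eqref{eq:planes} are planes, and (4) and (5) hold.

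Apply Lemma~\ref{lem:switch} to each $Q\in\cQ$ and its chosen $B$, and call the resulting family $\cB_Q$. By~(4), these families use pairwise disjoint sets of lines, none of them in $\cU_0$. So they are disjoint subfamilies of $\cT^*$. Replace each $\cB_Q$ by a decomposition of its union that contains $Q$. This gives a $K_k$-decomposition of $G-L$ that contains $\cQ$. Finally, replace $\cQ$ by a $K_k$-decomposition of $A'\cup L$. The result decomposes $G$, which proves Theorem~\ref{thm:partite}.\qed

\section{Concluding remarks}\label{sec:concl}
The exponent that our proof gives in Theorem~\ref{thm:main} is large, while Fisher's inequality only requires it to be at least two. We do not know its true value. The most interesting question left open concerns hypergraphs.

\begin{problem}
Let $t\ge3$ be fixed. Is there a constant $C_t$ such that a Steiner system $S(t,k,n)$ exists whenever the divisibility conditions hold and $n\ge k^{C_t}$?
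\end{problem}
\noindent
Our approach would first need an analogue of Lemma~\ref{lem:iterate}, namely a packing that misses only a $k^{-C}$ fraction of the $t$-sets for a large constant $C$.

For random host graphs of constant density, the template of Section~\ref{sec:partite} is not available. An exact version of the partitions in~\cite{GPW} therefore seems to require other ideas.

\begin{problem}
Fix $p\in(0,1)$. Is there $c>0$ such that a random $d$-regular graph with $d\sim pn$ has a resolvable $K_k$-decomposition with high probability, whenever $k\le c\log n$, $k\mid n$ and $k-1\mid d$?
\end{problem}

\small
\normalsize

\appendix
\section{Adjusting divisibility: proof of Corollary~\ref{cor:pbd}}\label{app}
For large $C$ and $n\ge k^C$, Theorem~\ref{thm:dense} decomposes every $K_k$-divisible $n$-vertex graph whose complement has maximum degree at most $k^{10}$. We reduce both parts of the corollary to this fact.

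\begin{proof}[Proof of Corollary~\ref{cor:pbd}(i)]
It suffices to find edge-disjoint cliques with sizes in $K$ whose union $F$ satisfies
\begin{equation}\label{eq:F}
\Delta(F)\le3k^4\qquad\text{and}\qquad K_n-F\text{ is $K_k$-divisible}.
\end{equation}
By the two gcd conditions, there are integers $0\le a_s<k$ and $kn\le b_s\le2kn$, for $s\in K$, with
\[
\sum_sa_s(s-1)\equiv n-1\pmod{k-1},\qquad \sum_sb_s\,s(s-1)\equiv n(n-1)\pmod{k(k-1)} .
\]
For each $s\in K$, take $b_s$ abstract blocks with $s$ slots each. Give $a_s$ of these slots to each of the vertices $1,\dots,n-1$. Group the other slots into bundles of size $k-1$, and spread the bundles as evenly as possible over $[n]$. Give any remainder to vertex $n$. In total, each vertex receives at most $3k^3$ slots.

Let each slot of an $s$-block have weight $s-1$. By the first congruence, each of the vertices $1,\dots,n-1$ has total weight $n-1$ modulo $k-1$. By the second, so does vertex $n$.

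View the slots as the edges of a bipartite multigraph between blocks and vertices. We remove its cycles of length two, and then those of length four, by repeating the following step. Take a slot $Bv$ on such a cycle. Choose a slot $B'v'$ with $|B'|=|B|$ whose ends have distance at least four from both $B$ and $v$. This is possible because $b_s\ge n$, while only $k^{O(1)}$ slots are closer. Replace the two slots by $Bv'$ and $B'v$.

This step preserves all total weights, destroys the chosen cycle, and creates no cycle of length two. If the multigraph was simple, it creates no cycle of length four either. At the end, the blocks are edge-disjoint cliques whose union satisfies~\eqref{eq:F}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pbd}(ii)]
The conditions remain true if we replace $\lambda$ by $\gcd(\lambda,k(k-1))$. Since blocks may be repeated, we may thus assume that $\lambda\le k^2$. Take a graph $F$ satisfying~\eqref{eq:F}, using $K=\{2,k\}$.

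The Sauer--Spencer theorem~\cite{SS} says that two $n$-vertex graphs whose maximum degrees satisfy $2\Delta_1\Delta_2<n$ can be placed edge-disjointly in $K_n$. So $K_n$ contains edge-disjoint copies $F_1,\dots,F_\lambda$ of $F$. Their union $F^*$ has maximum degree at most $3k^6$. It is $K_k$-divisible, because $\lambda K_n=F^*+\sum_i(K_n-F_i)$ as multigraphs.

Greedily extend the edges of $F^*$ to edge-disjoint copies of $K_k$, using edges outside $F^*$. Add the vertices one at a time, and add no vertex more than $4k^7$ times. At most $n/2$ vertices reach this limit, and the edges of $F^*$ together with the used edges have maximum degree at most $5k^8$. So a choice is always available.

The graph $A$ of added edges is $K_k$-divisible, since $F^*$ and $F^*\cup A$ are. Decompose $K_n-F_1-A$, and $K_n-F_i$ for $2\le i\le\lambda$. Together with the cliques of $F^*\cup A$, these decompositions cover every pair exactly $\lambda$ times.
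\end{proof}

\end{document}
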